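# Lyapunov exponents over Markov shifts: continuity in every dimension and a sharp bunching threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all Lyapunov exponents of a $GL_d(\mathbb R)$-cocycle over a finite Markov chain depend continuously on the matrices and the transition probabilities, for every $d$ and with no irreducibility assumption on the matrices. More generally, the top exponent of a fiber-bunched $\alpha$-Hölder cocycle over a Gibbs measure is continuous when $\lambda_1+\lambda_2-2\lambda_d<\alpha$. This threshold is sharp. In particular, the continuity theorem for fiber-bunched cocycles, known for $d=2$, fails for every $d\ge3$.

## 1. Introduction

Let $\sigma:\Sigma\to\Sigma$ be a mixing two-sided subshift of finite type on a finite alphabet, with metric $\operatorname{dist}(z,z')=e^{-\min\{|i|:\,z_i\ne z_i'\}}$. Let $d\ge2$ and $\alpha>0$. For $A:\Sigma\to GL_d(\mathbb R)$ put $A^n(z)=A(\sigma^{n-1}z)\cdots A(z)$. Write $\lambda_1(A,\mu)\ge\dots\ge\lambda_d(A,\mu)$ for the Lyapunov exponents with respect to an ergodic measure $\mu$.

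A $C^\alpha$ cocycle is *fiber-bunched* if $\sup_z\|A^n(z)\|\,\|A^n(z)^{-1}\|<e^{\alpha n}$ for some $n$. This implies $\lambda_1-\lambda_d<\alpha$. A *Gibbs measure* is the equilibrium state of a Hölder potential. For Gibbs measures, $\mu_k\to\mu$ means that the potentials converge in some Hölder norm.

### Previous results

For $d=2$, continuity of the exponents was proved by Bocker and Viana [BV] for independent products, and by Malheiro and Viana [MV] for Markov chains. Backes, Brown and Butler [BBB] extended it to two-dimensional cocycles with invariant holonomies, including all fiber-bunched ones. This proved a conjecture of Viana.

For arbitrary $d$, Avila, Eskin and Viana [AEV] proved continuity for compactly supported *independent* products. Barrientos [Ba] added a pointwise Hölder estimate when the top exponent is simple.

Without independence, the higher-dimensional results known to us require nondegeneracy assumptions. Examples are quasi-irreducibility with a simple top exponent for Markov cocycles [CDKM], and pinching and twisting for fiber-bunched cocycles [DKP]. Tall's recent modulus of continuity for Markov cocycles [T] is two-dimensional. The Hölder discontinuity examples of [BV] and Butler [Bu] are not fiber-bunched.

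### New results

**Theorem A.** *Let $A$ be fiber-bunched, let $A_k\to A$ in $C^\alpha$, and let $\mu_k\to\mu$ be Gibbs measures. Write $\lambda_i=\lambda_i(A,\mu)$.*

1. *If $\lambda_1+\lambda_2-2\lambda_d<\alpha$, then $\lambda_1(A_k,\mu_k)\to\lambda_1$. If $2\lambda_1-\lambda_{d-1}-\lambda_d<\alpha$, then $\lambda_d(A_k,\mu_k)\to\lambda_d$.*
2. *If $d(\lambda_1-\lambda_d)<\alpha$, then $\lambda_i(A_k,\mu_k)\to\lambda_i$ for every $i$.*
3. *If the $A_k$ depend only on $(z_i)_{i\ge0}$, then both extremal exponents converge, with no further condition.*

A cocycle depending only on $z_0$ satisfies (2) for large $\alpha$. A Markov measure is the equilibrium state of $\log P_{z_0z_1}$. This gives the theorem of [MV] in every dimension and for every exponent.

**Corollary B.** *For every $d$, all Lyapunov exponents of a Markov product of matrices $A(1),\dots,A(q)\in GL_d(\mathbb R)$ are jointly continuous in the matrices and the stochastic matrix $P$, where $P$ ranges over the primitive matrices with a given set of positive entries.*

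The set of positive entries must be fixed even for $d=2$, so [MV] should be read with this convention. To see this, adapt Kifer's example [K]. Let $A(1)=\operatorname{diag}(2,1/2)$, and let $A(2)=A(3)$ exchange the two basis vectors. Take $P_{11}=P_{12}=1/2$, $P_{21}=\epsilon$, $P_{23}=1-\epsilon$ and $P_{31}=1$. The top exponent is positive for $\epsilon=0$ and zero for $\epsilon>0$.

For $d=2$ the conditions in Theorem A(1) follow from fiber bunching. For $d\ge3$ they do not, and the threshold is sharp.

**Theorem C.** *Let $d\ge3$ and let $\chi_1>\chi_2\ge\dots\ge\chi_d$ satisfy*
$$\chi_1-\chi_d<\alpha<\chi_1+\chi_2-2\chi_d .$$
*On the full shift on four symbols there are a fully supported Bernoulli measure $\mu$ and a diagonal fiber-bunched cocycle $A$, depending only on $z_0$, with exponents $\chi_1,\dots,\chi_d$ and the following property. There are locally constant cocycles $B_m\to A$ in $C^\alpha$ with $\limsup_m\lambda_1(B_m,\mu)<\lambda_1(A,\mu)$.*

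For example, the spectrum $(0,-\alpha/10,-3\alpha/5)$ is allowed. Thus the theorem of [BBB] does not extend to any dimension $d\ge3$. We do not treat equality in the threshold or infinite alphabets, and we do not claim that Theorem A(2) is optimal.

**Sources of ideas.** The invariant slow subbundle of Section 3 goes back to Furstenberg and Kifer [FK] and is called the *equator* in [AEV]. That paper also uses an induction on the dimension of subspaces near the equator, by means of Margulis functions. Our induction uses the lifetimes of such subspaces and a backward stopping time. The reduction by holonomies is standard [BGV, BBB]. Stronger bunching assumptions for $d\ge3$ also occur in Bochi and Garibaldi [BG]. Lowering an exponent by means of rare words is the idea behind [K, BV, Bu].

## 2. Set-up

### Holonomies

We use the following standard facts about a convergent sequence of fiber-bunched cocycles ([BGV], [BBB, §3]).

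**(H)** Each cocycle has continuous holonomies $H^s_{z,z'}$, defined when $z_{\ge0}=z'_{\ge0}$, and $H^u_{z,z'}$, defined when $z_{\le0}=z'_{\le0}$. Wherever the terms are defined, each family satisfies
$$H_{z',z''}H_{z,z'}=H_{z,z''},\qquad A(z')H_{z,z'}=H_{\sigma z,\sigma z'}A(z),\qquad \|H_{z,z'}-I\|\le C\operatorname{dist}(z,z')^\alpha ,$$
with $C$ independent of $k$. The cocycles $A_k$ and their holonomies converge uniformly to $A$ and its holonomies.

Property (H) passes to exterior powers and to inverse transposes.

**Theorem 2.1.** *Assume (H), and let $\mu_k\to\mu$ be Gibbs measures. Suppose $\lambda:=\lambda_1>\lambda_d$, and let $\lambda'$ be the largest exponent of $(A,\mu)$ smaller than $\lambda$. Take $\theta=1/2$; if all unstable holonomies are the identity, $\theta=1$ is also allowed. If*
$$c_0:=\theta\alpha-(1-\theta)\lambda-\theta\lambda'+\lambda_d>0,$$
*then $\lambda_1(A_k,\mu_k)\to\lambda$.*

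*Deduction of Theorem A.* The top exponent is upper semicontinuous, being $\inf_n\frac1n\int\log\|A^n\|\,d\mu$. It is also at least $\frac1d\int\log|\det A|\,d\mu$. Hence it is continuous when $\lambda_1=\lambda_d$.

Otherwise, (1) follows from Theorem 2.1 applied to $A$ and to its inverse transpose, since $\lambda'\le\lambda_2$. For (2), apply the same reasoning to each exterior power. Its extremal exponents differ by at most $\frac d2(\lambda_1-\lambda_d)<\alpha/2$.

For (3), reverse the order of the coordinates and transpose the matrices. This preserves the exponents and fiber bunching. The new cocycles depend only on $z_{\le0}$, so their unstable holonomies are the identity. Take $\theta=1$, for which $c_0=\alpha-(\lambda'-\lambda_d)>0$. Inverse transposes give the assertion for $\lambda_d$. ∎

Sections 2–7 prove Theorem 2.1. Constants $C,K$ depend only on the sequence $(A_k,\mu_k)$. We usually omit the index $k$.

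### Measures

Let $\mathbb P_y$ be the conditional law of $z$ under $\mu_k$ given the past $z_{\le0}=y$, with expectation $\mathbb E_y$. By the Ruelle–Perron–Frobenius theorem, it is defined for every $y$. The logarithms of its allowed transition probabilities are uniformly Hölder and converge uniformly as $k\to\infty$. Also $\mu_k\to\mu$ weakly ([Bo], [BBB, §3]). Bounded distortion gives the following, uniformly in $k$.

* **(G1)** If $y,y'$ end in the same symbol, the laws of $z_{\ge0}$ under $\mathbb P_y$ and $\mathbb P_{y'}$ agree up to a factor $K$. Their relative density tends uniformly to $1$ as $y'\to y$.
* **(G2)** The law of $z_{\ge0}$ under $\mathbb P_y$ agrees up to a factor $K$ with its law under $\mu_k$ restricted to $\{z_0=y_0\}$. In particular $\mu_k(F\cap F')\le K\mu_k(F)\mu_k(F')$ when $F$ depends on $z_{\le t}$ and $F'$ depends on $z_{\ge t}$.
* **(G3)** Each allowed symbol has conditional probability at least $1/K$ given all earlier symbols. The same holds given all later symbols.

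### Reduction to the past

Fix an admissible infinite continuation of each symbol. Let $\bar z$ be $z_{\le0}$ followed by the continuation of $z_0$, and put $\Psi(z)=H^u_{z,\bar z}$. For $s\le t$ define
$$G_{s,t}(z)=\Psi(\sigma^tz)\,A^{t-s}(\sigma^sz)\,\Psi(\sigma^sz)^{-1}.$$
This cocycle has the same exponents as $A$. By (H), $G_{s,t}$ depends only on $z_{\le t}$. An *orbit along $z$* is a sequence $v_t=G_{0,t}(z)v$ with $v\neq0$. Orbits of subspaces are defined in the same way.

If $z_{\ge t}=z'_{\ge t}$, put
$$H_t(z,z')=\Psi(\sigma^tz')\,H^s_{\sigma^tz,\sigma^tz'}\,\Psi(\sigma^tz)^{-1}.$$
These maps and their inverses are uniformly bounded. They compose consistently and carry orbits along $z$ to orbits along $z'$. They depend on the future, and the next lemma controls this dependence.

**Lemma 2.2.** *Suppose $z_{\ge0}=z'_{\ge0}$. Let $v_t$ be an orbit along $z$ and let $u_t=H_t(z,z')v_t$. For each $t\geq0$ there is a vector $\hat u_t$, determined by $v_0$, $z_{\le t}$ and $z'_{\le t}$, such that*
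$$\|\hat u_t-u_t\|\le Ce^{-\alpha\theta t}\,\|G_{m,t}(z')\|\,\|u_m\|,\qquad m=\lfloor\theta t\rfloor .$$

*Proof.* Obtain $\hat z,\hat z'$ by replacing the coordinates after $t$ by the fixed continuation of $z_t$. Put $\hat u_t=H_t(\hat z,\hat z')v_t$. Then
$$\hat u_t-u_t=G_{m,t}(z')\big(H_m(\hat z,\hat z')-H_m(z,z')\big)v_m .$$
The two stable holonomies involved are $I+O(e^{-\alpha m})$. Moreover,
$$\Psi(\sigma^m\hat z)=\Psi(\sigma^mz)H^u_{\sigma^m\hat z,\sigma^mz}=\Psi(\sigma^mz)+O(e^{-\alpha(t-m)}),$$
and likewise for $z'$. This proves the bound for $\theta=1/2$. When $\theta=1$ we have $\Psi=I$, and the second error is absent. ∎

## 3. The equator of the limit cocycle

In this section all objects belong to $(A,\mu)$. Let
$$E(z)=\{v:\ \limsup\tfrac1n\log\|G_{0,n}(z)v\|\le\lambda'\},\qquad S_y=\{v:\ \mathbb P_y(v\in E(z))=1\}.$$
The subspaces $E(z)$ are invariant under the cocycle and under the maps $H_0$. By Oseledets' theorem and (G2), $E(z)$ is proper $\mathbb P_y$-almost surely. So $S_y$ is a proper subspace, and $S_y\subset E(z)$ almost surely.

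We will use a consequence of (G2), which also holds for each fixed $k$:

**(T)** Suppose $f_n/n$ converges to a constant in $\mu$-probability, and $f_n(z)-f_n(z')$ is uniformly bounded for $z_{\ge0}=z'_{\ge0}$. Then the convergence holds in $\mathbb P_y$-probability, uniformly in $y$.

This applies to $f_n=\log\|G_{0,n}^{\pm1}\|$.

**Lemma 3.1.**

1. *The family $S_y$ has constant dimension, is continuous, and is invariant under the cocycle.*
2. *$\sup_{y,v}\mathbb P_y\big(\operatorname{dist}(v,E(z))<\epsilon\operatorname{dist}(v,S_y)\big)\to0$ as $\epsilon\to0$.*
3. *If $z_{\ge0}=z'_{\ge0}$ and the pasts of $z,z'$ are $y,y'$, then $H_0(z,z')S_y=S_{y'}$.*

*Proof.* Put $\phi(y,v,\epsilon)=\mathbb P_y(\operatorname{dist}(v,E(z))\le\epsilon)$ for $\epsilon\ge0$. For a fixed future, $E(z)$ depends continuously on the past, by holonomy invariance. By (G1) and Fatou's lemma, $\phi$ is upper semicontinuous.

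(1) The set $\{(y,v):v\in S_y\}$ is therefore closed. So the set $O$ on which $\dim S_y$ is minimal is open. Whenever $ya$ is admissible, the cocycle maps $S_y$ into $S_{ya}$, so $\dim S_y\le\dim S_{ya}$. Every past can be extended by a finite word to a past in $O$. Hence the dimension is constant, and continuity and invariance follow.

(2) The value $\phi(y,v,0)$ depends only on $y$ and the line spanned by $v$ modulo $S_y$. On the compact set $\{(y,v):v\perp S_y,\ \|v\|=1\}$ it is less than $1$, hence at most some $\phi_0<1$.

If $v\notin S_y$, its orbit stays outside the bundle $S$. Thus $\mathbb P_y(v\in E\mid z_{\le t})\le\phi_0$ for all $t$. Martingale convergence gives $\phi(y,v,0)=0$. Upper semicontinuity on the same compact set now gives (2).

(3) Let $v\in S_y$, and choose the common future with law $\mathbb P_{y'}$. In the notation of Lemma 2.2, almost surely $u_t\in E(\sigma^tz')$ for all $t$. By that lemma and (T), in probability,
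$$\|\hat u_t-u_t\|\le e^{(-\theta\alpha+(1-\theta)\lambda+\theta\lambda')t+o(t)}=e^{(\lambda_d-c_0)t+o(t)} .$$
This bounds $\operatorname{dist}(\hat u_t,E(\sigma^tz'))$. Let $S_t$ denote the equator along $z'$ at time $t$. Apply (2) conditionally on $z'_{\le t}$, with $\epsilon=1/t$. It gives the same exponential bound for $\operatorname{dist}(\hat u_t,S_t)$, and hence for $\operatorname{dist}(u_t,S_t)$.

On the other hand,
$$\operatorname{dist}(u_t,S_t)\ge e^{\lambda_dt-o(t)}\operatorname{dist}(u_0,S_{y'}).$$
Since $c_0>0$, we get $u_0\in S_{y'}$ almost surely. By continuity and full support, this holds for every future. ∎

## 4. Scales and losses

We return to $(A_k,\mu_k)$. The bundle $S$ always denotes the equator of the limit. Put
$$\Gamma=\lambda-\lambda',\qquad \angle(v,W)=\frac{\operatorname{dist}(v,W)}{\|v\|},\qquad r(y,v)=\angle(v,S_y).$$
Along an orbit, $r(v_t)$ is computed using the past at time $t$. For a subspace, $r(W_t)$ is the maximum over its nonzero vectors. The *loss* of an orbit is
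$$\ell_{s,t}=\lambda(t-s)-\log\frac{\|v_t\|}{\|v_s\|}.$$
It is additive in time, and $|\ell_{s,t}|\le C(t-s)$.

Fix a nonprincipal ultrafilter on the indices $k$. Through Section 7, limits in $k$, the symbols $o$ and $O$, and "for large $k$" refer to this ultrafilter. As it is arbitrary, and by upper semicontinuity, it suffices to prove $\lim_k\lambda_1(A_k,\mu_k)\ge\lambda$.

A *scale* is a sequence of positive integers $n=(n_k)$ tending to infinity. We write $n\ll N$ if $n/N\to0$. We use the diagonal principle: if for each fixed $i$ a statement $Q(i,k)$ holds for large $k$, then $Q(i_k,k)$ holds for large $k$ for some $i_k\to\infty$.

Let $Z(n,\rho)$, a function of $z$, be the least nonnegative number such that every orbit satisfies, for all $0\le s\le t\le n$,
$$\lambda_d(t-s)-Z\le\log\frac{\|v_t\|}{\|v_s\|}\le\lambda(t-s)-\Gamma\,\#\{i\in[s,t):r(v_i)\le\rho\}+Z. \tag{4.1}$$
It is nondecreasing in $n$ and $\rho$. For $t\le n$, (4.1) implies
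$$\ell_{0,t}^+\le\ell_{0,n}+Z(n,0),\qquad \Gamma\,\#\{0\le i<n:r(v_i)\le\rho\}\le\ell_{0,n}+Z(n,\rho). \tag{4.2}$$

**Lemma 4.1.** *For every $\epsilon>0$ there is $\rho>0$ such that $\lim_k\sup_y\mathbb E_yZ(n,\rho)/n\le\epsilon$ for every scale $n$. In particular, $\sup_y\mathbb E_yZ(n,\rho_k)=o(n)$ whenever $\rho_k\to0$.*

*Proof.* Write $G^\infty$ for the limit cocycle, and put
$$f_L=\Big(\tfrac1L\log\|G^\infty_{0,L}\|-\lambda\Big)^++\Big(\tfrac1L\log\|(G^\infty_{0,L})^{-1}\|+\lambda_d\Big)^++\Big(\tfrac1L\log\|G^\infty_{0,L}|_S\|-\lambda'\Big)^+ .$$
The last term is zero if $S=0$. These functions are continuous, and $\int f_L\,d\mu\to0$ as $L\to\infty$.

Fix $L$ and $\eta>0$. For small $\rho$ and large $k$, every orbit satisfies
$$\lambda_d-f_L(\sigma^iz)-\eta\le\tfrac1L\log\frac{\|v_{i+L}\|}{\|v_i\|}\le\lambda-\Gamma1_{\{r(v_i)\le\rho\}}+f_L(\sigma^iz)+\eta .$$
Summing over $s\le i<t$ gives $Z(n,\rho)\le\sum_{i<n}f_L(\sigma^iz)+\eta n+CL$.

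Approximate $f_L$ uniformly by a function of finitely many coordinates, and use (G2) and weak convergence. The limit in the statement is then at most $K\int f_L\,d\mu+C\eta$. Take $L$ large and $\eta$ small. ∎

For a scale $n$ define
$$\Delta(n)=\sup_{\rho>0}\ \lim_k\ \sup_{r(y,v)\ge\rho}\frac{\mathbb E_y\ell_{0,n}}{n}\in[0,C].$$
Call $n$ *good* if $\Delta(n)=0$.

**Lemma 4.2.** *Good scales exist. Every scale satisfies $\Delta(2n)\le C\Delta(n)$. If $n$ is good, then some scale $N\gg n$ is good.*

*Proof.* For the limit cocycle, Oseledets' theorem gives
$$\frac1L\log\inf_{v\notin E(z)}\frac{\|G^\infty_{0,L}(z)v\|}{\operatorname{dist}(v,E(z))}\to\lambda\qquad\mu\text{-almost everywhere}.$$
Combine this with (T) and Lemma 3.1(2). For each $\rho>0$, the expected loss of the limit cocycle over $L$ steps is at most $o(L)$, uniformly on $\{r\ge\rho\}$. For fixed $L$, expected losses converge uniformly as $k\to\infty$. The diagonal principle gives a good scale.

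Next let $n\le n'\le3n/2$. For $n/2\le t<n$, (4.2) gives
$$\ell_{0,n'}\le\ell_{0,n}+\ell_{t,t+n}+2Z(2n,0).$$
Conditioning at time $t$ gives, for fixed $\rho>0$,
$$\mathbb E_y\ell_{t,t+n}\le n\Delta(n)+o(n)+Cn\,\mathbb P_y(r(v_t)\le\rho).$$
Average over $t$ and use the second inequality of (4.2). Take the limit in $k$, and then let $\rho\to0$ using Lemma 4.1. This yields $\Delta(n')\le C\Delta(n)$. Two applications give the assertion for $2n$.

If $n$ is good, then so is $2^in$ for each fixed $i$. The diagonal principle gives the last assertion. ∎

Call a scale $n$ *$j$-good* if it is good and
$$\inf_{y,\ \dim X=j}\mathbb E_y\log\|G_{0,n}|_X\|\ge\lambda n-o(n).$$
Every good scale is $d$-good. We will descend from $d$ to $1$.

## 5. Growth transverse to a trapped subspace

**Lemma 5.1.** *There is a constant $C_1$ with the following property. Let $1\le j<d$, let $n$ be $(j+1)$-good, let $N\gg n$, and let $\rho_k\to0$. Take pasts $y,y'$ ending in the same symbol, a vector $v\neq0$, and a $j$-plane $W$. Let $z,z'$ have these pasts and a common future with law $\mathbb P_{y'}$. Let $v_t$ be the orbit of $v$ along $z$, and $W_t$ the orbit of $W$ along $z'$.*

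*There is a random variable $R\ge0$, with $\mathbb ER=o(N)$ uniformly in $y,y',v,W$, such that the following holds. If $t_1\le2N$ and $r(W_t)\le\rho_k$ for $0\le t\le t_1$, then*
$$\ell_{0,t_1}(v)\le C_1\log\frac1\delta+R,\qquad\text{where }\delta=\angle(H_0(z,z')v,W).$$

*Proof.* We may assume $\delta>0$. All products in this proof are along $z'$. Let $u_t,\hat u_t$ be as in Lemma 2.2. Let $e_t$ be the component of $u_t$ orthogonal to $W_t$, and put $D_t=\|e_t\|$.

We have $G_{i-1,i}e_{i-1}=e_i+w_i$ with $w_i\in W_i$ and $\|w_i\|\le CD_i$. Hence $G_{s,t}e_s=e_t+\sum_{s<i\le t}G_{i,t}w_i$. With $Z=Z(2N,\rho_k)$, inequality (4.1) gives, for $s\le t\le t_1$,
$$e^{\lambda_d(t-s)-Z}\le\frac{D_t}{D_s}\le e^{\lambda(t-s)+Z},\qquad \|G_{s,t}|_{W_s}\|\le e^{\lambda'(t-s)+Z}, \tag{5.1}$$
$$\|G_{s,t}e_s\|\le C\sum_{i=s}^te^{\lambda'(t-i)+Z}D_i. \tag{5.2}$$
Inside a block $[t,t+n]\subset[0,t_1]$, the same bounds hold with $Z$ replaced by $Z_t=Z(n,\rho_k)(\sigma^tz')$.

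*Step 1: the approximation $\hat u_t$ becomes accurate modulo $W_t$.* Since $\|u_0\|=D_0/\delta$ and $\lambda'\ge\lambda_d$, (5.1) and (5.2) imply
$$\|u_m\|\le CN\delta^{-1}e^{(\lambda'-\lambda_d)m+2Z}D_m .$$
Insert this in Lemma 2.2. Use $\|G_{m,t}\|\le e^{\lambda(t-m)+Z}$ and $D_m\le e^{-\lambda_d(t-m)+Z}D_t$. We obtain
$$\|\hat u_t-u_t\|/D_t\le CN\delta^{-1}e^{-c_0t+4Z}.$$
Put $t_0=C'(\log(1/\delta)+Z+\log N+n)$, with $C'$ a large constant. For $t_0\le t\le t_1$ it follows that
$$\|\hat u_t-u_t\|/D_t\le\min\big\{1/2,\ e^{\lambda'n}/\|G_{t,t+n}\|\big\}. \tag{5.3}$$

*Step 2: growth in one block.* For each $t$ choose a $(j+1)$-plane $X_t$, determined by $z'_{\le t}$, that contains $W_t$ and $\hat u_t$. Put
$$R_t=\lambda n-\log\|G_{t,t+n}|_{X_t}\|+2Z_t\ge0 .$$
Since $n$ is $(j+1)$-good, conditioning at time $t$ and Lemma 4.1 give $\mathbb ER_t=o(n)$, uniformly.

Suppose $t_0\le t\le t_1-n$. Put
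$$b_t=\lambda n-\log(D_{t+n}/D_t),\qquad c=\Gamma/(\lambda-\lambda_d)\in(0,1].$$
By (5.3),
$$\|G_{t,t+n}|_{X_t}\|\le C\big(e^{\lambda'n+Z_t}+\|G_{t,t+n}e_t\|/D_t\big). \tag{5.4}$$
For $0\le h\le n$, the two bounds on $D$ in (5.1) give
$$e^{\lambda'h+Z_t}\frac{D_{t+n-h}}{D_t}\le e^{\lambda n+2Z_t}\min\big\{e^{-\Gamma h},\,e^{-b_t+(\lambda'-\lambda_d)h}\big\}\le e^{\lambda n+2Z_t-cb_t}.$$
The last inequality takes the geometric mean with weights $1-c$ and $c$. Also $cb_t\le\Gamma n+Z_t$ by (5.1), so the first term in (5.4) obeys the same bound. Therefore (5.2) and (5.4) yield
$$cb_t\le R_t+\log(Cn).$$

*Step 3: summation.* We have $\|v_{t_1}\|/\|v_0\|\ge\delta D_{t_1}/(CD_0)$. Sum Step 2 over the multiples $t$ of $n$ in $[t_0,t_1-n]$. At most $t_0+2n$ time steps remain, and each contributes at most $C$. This proves the lemma with
$$R=C\Big(Z+\log N+n+\sum_{t\in n\mathbb Z\cap[0,2N)}\big(R_t+\log(Cn)\big)\Big),$$
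whose expectation is $o(N)$. ∎

## 6. A backward stopping time

Choose $\rho_0\in(0,1)$ from Lemma 4.1 with $\epsilon=\Gamma/4$. For $1\le j<d$ define
$$q_j(t)=\sup_{y,\ \dim W=j}\mathbb P_y\big(r(W_i)\le\rho_0\text{ for all }0\le i\le t\big).$$
This function is nonincreasing, and the Markov property gives $q_j(s+t)\le q_j(s)q_j(t)$.

**Proposition 6.1.** *There is $p\in(0,1)$ with the following property. If $n$ is $(j+1)$-good, $N\gg n$, and $q_j(3N)>1-p$ for large $k$, then $N$ is good.*

*Proof.* All constants below are independent of $p$.

*Step 1: a likely trapping event.* Choose a past and a $j$-plane whose orbit satisfies $r\le\rho_0$ up to time $3N$ with probability greater than $1-p$.

Fix $\rho>0$. Because $n$ is good, (4.2) shows that an orbit starting with $r\ge\rho$ stays in $\{r\le\rho_0\}$ for $n$ steps with probability at most $1/4+o(1)$. Apply this at the first time that $r(W_t)>\rho$. For large $k$, it shows that $r(W_t)\le\rho$ for all $t\le3N-n$ with probability at least $1-2p$. By the diagonal principle, we may replace $\rho$ by a sequence $\rho_k\to0$.

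Every symbol $a$ can be reached from the chosen past by a word of bounded length. By (G3), this word has probability bounded below. Conditioning on it gives a past $y^a$ ending in $a$, and a $j$-plane $W^a$, whose orbit satisfies $r\le\rho_k$ up to time $2N$ with probability at least $1-Cp$.

For $z\in\Sigma$, let $z^*$ be the point with past $y^{z_0}$ and future $z_{>0}$. Let $W_t(z)$ be the orbit of $W^{z_0}$ along $z^*$, and put
$$\mathcal G=\{z:\ r(W_t(z))\le\rho_k\text{ for }0\le t\le2N\}.$$
This event depends only on $z_0,\dots,z_{2N}$. By (G2), $\mu_k(\mathcal G^c)\le Cp$.

*Step 2: the stopping time.* Put
$$M_t=\mu_k(\mathcal G^c\mid z_{\ge t}),\qquad \tau=\max\big(\{0\}\cup\{t\ge0:M_t>1/(2K)\}\big).$$
By (G2), $M_t\le Cp$ for $t\ge2N$. Hence $\tau<2N$ if $p$ is small. The event $\{\tau=t\}$ depends only on $z_{\ge t}$. By (G3), $M_t\le KM_{t+1}$. This and Doob's inequality give
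$$M_t\le\tfrac12\ \text{ for all }t\ge\tau,\qquad\mu_k(\tau>0)\le Cp. \tag{6.1}$$

Fix $\rho_*>0$ and a sequence of pairs $(y,v)$ with $r(y,v)\ge\rho_*$. For $1\le h\le N$, let $\Omega_h=\{z_h=y_0\}$. On $\Omega_h$, let $\tilde z$ have past $y$ at time $h$ and agree with $z$ from time $h$ on. Consider the orbit $\tilde v_t=G_{h,t}(\tilde z)v$, with losses $\tilde\ell_{s,t}$. Put $\tau_h=\max(\tau,h)$.

*Step 3: no loss after the stopping time.* We claim that for every fixed $\rho>0$, uniformly in $h$,
$$\int_{\Omega_h\cap\{r(\tilde v_{\tau_h})>\rho\}}\tilde\ell^{\,+}_{\tau_h,2N}\,d\mu_k=o(N). \tag{6.2}$$

Fix $\epsilon>0$ and put $w=\lceil\epsilon N\rceil$. The domain of integration is covered by boundedly many events
$$F_s=\Omega_h\cap\{r(\tilde v_{\tau_h})>\rho\}\cap\{s-w<\tau_h\le s\},\qquad s\in w\mathbb N .$$
It suffices to show that $\tilde\ell_{\tau_h,2N}\le C\epsilon N$ on each $F_s$, outside a set of measure $o(1)$, with $C$ independent of $\epsilon$. This is immediate when $2N-s\le C_2\epsilon N$, where the constant $C_2$ is chosen below. Assume that $2N-s>C_2\epsilon N$.

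Given $z$ with law $\mu_k$, draw $z'$ from $\mu_k(\,\cdot\mid z_{\ge t})$ with $t=\min(\tau_h,s)$. This is a backward stopping time, so $z'$ also has law $\mu_k$. Given $(z,z')$, draw $z''$ from $\mu_k(\,\cdot\mid z_{\ge s})$. By (6.1),
$$\mathbb P(z',z''\in\mathcal G\mid z)\ge\tfrac14\qquad\text{on }F_s. \tag{6.3}$$

Each of the pairs $(z,z'')$ and $(z',z'')$ consists of two conditionally independent samples of $\mu_k$ given their common coordinates from time $s$ on. By (G1) and (G2), given the symbol at time $s$, the joint law of the two pasts and the common future is at most a constant times the product of its marginals. So Lemma 5.1 applies to each pair from time $s$ on, with an error $R=o(N)$ in probability. This remains true when the pasts are modified as in the definitions of $\tilde z$ and $z^*$, since these modifications depend only on the pasts.

Work on $F_s\cap\{z',z''\in\mathcal G\}$, and write $W'_t=W_t(z')$ and $W''_t=W_t(z'')$. Identify the fibers over points with a common future by the maps $H_t$. This changes angles by bounded factors only.

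At time $\tau_h$, the points $\tilde z$ and $(z')^*$ have a common future. By Lemma 3.1(3) and uniform convergence of holonomies, the image of $W'_{\tau_h}$ over $\tilde z$ has $r=o(1)$. Thus $\angle(\tilde v_{\tau_h},W'_{\tau_h})\ge\rho/2$ there. Fewer than $w$ steps separate $\tau_h$ from $s$. So, for a constant $C_3$ and large $k$,
$$\angle(\tilde v_s,W'_s)\ge e^{-C_3\epsilon N}. \tag{6.4}$$

Choose an orthonormal basis of $W'_s$ determined by $z'_{\le s}$. Since $z'\in\mathcal G$, (4.1) and Lemma 4.1 show that each basis vector $e$ has loss at least $\Gamma(2N-s)-o(N)$ on $[s,2N]$, in probability. Lemma 5.1 for the pair $(z',z'')$ therefore gives, in probability,
$$\angle(e,W''_s)\le\exp\big(-\Gamma C_2\epsilon N/C_1+o(N)\big).$$
Choose $C_2=2C_1C_3/\Gamma$. Then this angle is negligible compared with (6.4). Hence $\angle(\tilde v_s,W''_s)\ge C^{-1}e^{-C_3\epsilon N}$ outside an event of probability $o(1)$.

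Lemma 5.1 for the pair $(z,z'')$ now gives $\tilde\ell_{s,2N}\le C_1C_3\epsilon N+o(N)$ in probability. Thus the event $F_s\cap\{\tilde\ell_{\tau_h,2N}>C\epsilon N\}$ meets $\{z',z''\in\mathcal G\}$ in a set of probability $o(1)$. That event depends only on $z$, so by (6.3) it has probability $o(1)$ itself. This proves (6.2).

*Step 4: absorbing the remaining loss.* Let $\rho<\rho_*$. By (4.2) and (G2),
$$\mathbb E_y\ell_{0,N}\le K\int_{\Omega_h}\tilde\ell^{\,+}_{h,2N}\,d\mu_k+o(N).$$
Split the loss at $\tau_h$ and use (6.2). When $\tau_h=h$, the condition $r(\tilde v_{\tau_h})>\rho$ holds automatically. The integral is therefore at most
$$o(N)+\sum_{h<t<2N}\int_{\Omega_h\cap\{\tau=t\}}\big(\tilde\ell^{\,+}_{h,t}+CN1_{\{r(\tilde v_t)\le\rho\}}\big)\,d\mu_k .$$
The integrand depends on $z_{\le t}$, while $\{\tau=t\}$ depends on $z_{\ge t}$. By (G2),
$$\mathbb E_y\ell_{0,N}\le o(N)+C\sum_{h<t<2N}\mu_k(\tau=t)\Big(\mathbb E_y\ell^+_{0,t-h}+N\,\mathbb P_y(r(v_{t-h})\le\rho)\Big).$$
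Average over $h=1,\dots,N$, and apply (4.2) and (6.1):
$$\mathbb E_y\ell_{0,N}\le Cp\,\mathbb E_y\big(\ell_{0,2N}+Z(2N,\rho)\big)+o(N).$$
Divide by $N$, take the limit in $k$, and let $\rho\to0$. Since $\rho_*$ and the sequence $(y,v)$ were arbitrary, Lemma 4.2 gives
$$\Delta(N)\le Cp\,\Delta(2N)\le C'p\,\Delta(N).$$
For $p<1/C'$ this forces $\Delta(N)=0$. ∎

## 7. Proof of Theorem 2.1

Suppose that $\lim_k\lambda_1(A_k,\mu_k)<\lambda$. We show by downward induction that a $j$-good scale exists for every $j$. Lemma 4.2 gives the case $j=d$.

Let $n$ be $(j+1)$-good, and put $T=\inf\{t\ge1:q_j(t)\le1-p\}$.

First, $T$ is finite for large $k$. Otherwise Proposition 6.1 would make every scale $N\gg n$ good. But by (T), applied for each fixed $k$, we can choose $N_k\ge kn_k$ with
$$\sup_y\mathbb E_y\log\|G_{0,N_k}\|\le N_k\big(\lambda_1(A_k,\mu_k)+1/k\big),$$
and this scale is not good.

Next, there is a good scale $N_0$ with $T=O(N_0)$. If $T=O(n)$, take $N_0=n$. Otherwise $T\gg n$, and $N_0=\lfloor T/4\rfloor$ is good by Proposition 6.1.

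By Lemma 4.2 there is a good scale $N\gg N_0$. Choose a scale $N'$ with $N_0\ll N'\ll N$. Submultiplicativity gives $q_j(N')\to0$. So, with probability $1-o(1)$ uniformly, the orbit of any $j$-plane contains a vector with $r>\rho_0$ at some time at most $N'$. From the first such time, this vector has expected loss at most $o(N)$ over the next $N$ steps. The time shift costs at most $CN'=o(N)$, and so does the exceptional event. Thus $N$ is $j$-good, which completes the induction.

Finally let $n$ be $1$-good. Then $\mathbb E_y\log(\|v_n\|/\|v_0\|)\ge(\lambda-o(1))n$ uniformly in all $y$ and $v\ne0$. Iterating with the Markov property gives $\lambda_1(A_k,\mu_k)\ge\lambda-o(1)$, a contradiction. This proves Theorem 2.1, Theorem A and Corollary B. ∎

## 8. Proof of Theorem C

The notation in this section is independent of Sections 2–7. We first create rare words that almost annihilate the fast direction in a two-dimensional cocycle. The remaining error depends on distant symbols. We cancel it through a third coordinate, placing each correction near the midpoint of the symbols on which it depends.

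### 8.1. The cocycle and its resonances

Multiplying by a constant, assume $\chi_1=0$. Put $a=-\chi_d$ and $b=-\chi_2$, so that
$$0<b<a<\alpha<2a-b .$$
Choose $\nu\in(a/\alpha,1)$ and put $\gamma=a/\nu<\alpha$. Fix $\epsilon>0$ with $\epsilon<b/2$ and $5\epsilon<2a-b-\alpha$.

The symbols are $z_t=(x_t,\omega_t)\in\{\pm1\}\times\{0,1\}$. All these variables are independent, with $\mathbb Ex_t=-\nu$ and $\mu(\omega_t=1)=q$. The constant $q\in(0,1/2)$ is chosen below. Let
$$A(z)=\operatorname{diag}\big(1,\ e^{\gamma x_0},\ e^{bx_0/\nu}\big).$$
Its exponents are $0,-b,-a$, and $\|A\|\|A^{-1}\|=e^\gamma<e^\alpha$.

It suffices to treat this cocycle. For $d>3$, append the unperturbed diagonal entries $e^{-\chi_ix_0/\nu}$ for $2<i<d$. They have negative exponents and do not change $\|A\|\|A^{-1}\|$.

Let $m$ be large, and put $l=\lfloor\gamma m/(4\alpha)\rfloor$ and $\delta=e^{-\gamma m/2}$. Call $t$ a *marker* if $\omega_t\cdots\omega_{t+l}=01\cdots1$. This has probability $\pi=(1-q)q^l$. Marker words cannot overlap, so $i$ given distinct times are all markers with probability at most $\pi^i$.

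Put $J=\begin{pmatrix}1&-\delta\\ \delta&1\end{pmatrix}$. Let $D(z)=\operatorname{diag}(1,e^{\gamma x_0})J$ if $0$ is a marker, and $D(z)=\operatorname{diag}(1,e^{\gamma x_0})$ otherwise. Let $\tilde D=D\oplus e^{bx_0/\nu}$.

A function $f$ of the coordinates in $[-R,R]$ satisfies
$$\|f\|_{C^\alpha}\le3e^{\alpha R}\|f\|_\infty. \tag{8.1}$$
Since $\delta e^{\alpha l}\to0$, we have $\tilde D\to A$ in $C^\alpha$. Write
$$X_{s,t}=\sum_{s\le i<t}x_i,\qquad G_{s,t}=D^{t-s}(\sigma^sz),\qquad h_{s,t}=e^{bX_{s,t}/\nu},\qquad \tilde G_{s,t}=G_{s,t}\oplus h_{s,t}.$$
For consecutive markers $i<j$,
$$(G_{i,j+1})_{11}=1-e^{\gamma(X_{i,j}-m)}. \tag{8.2}$$

Call $i$ a *resonance* if it is a marker and the next marker $j$ satisfies $j-i\le m^2$ and $X_{i,j}=m$. This event depends only on the coordinates in $[i,i+2m^2]$. Its probability $p_m$ satisfies
$$\pi^2\big((1-\nu)/4\big)^m\le p_m\le m^2\pi^2 .$$
For the lower bound, take $j=i+m$, take all signs in $[i,j)$ positive, and take $\omega=0$ between the two marker words.

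Put $n=\lfloor1/(10p_m)\rfloor$. Choose $q$, independently of $m$, so small that $n\pi^3\le e^{-m}$ for large $m$. Note that $e^{cm}\le n\le e^{Cm}$ for some constants $c,C>0$.

Let $\mathcal E$ be the event that the following hold in $[-n,4n]$.

* **(R1)** No interval of length $2m^4$ contains three markers.
* **(R2)** $|\gamma X_{s,t}+a(t-s)|\le\frac\epsilon2\max(t-s,m^2)$ for all $s\le t$.
* **(R3)** There is exactly one resonance, and it lies in $[n,2n)$.

Condition (R1) fails with probability $O(nm^8\pi^3)=o(1)$. By Hoeffding's inequality, (R2) fails with probability $O(n^2e^{-cm^2})=o(1)$.

For (R3), resonances more than $2m^2$ apart are independent, while two closer resonances require three markers within distance $3m^2$. Bonferroni's inequality gives probability at least $np_m-5n^2p_m^2-o(1)$. Hence
$$\mu(\mathcal E)\ge\tfrac1{20}-o(1). \tag{8.3}$$

### 8.2. Estimates on $\mathcal E$

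An interval $[s,t)\subset[-n,4n]$ contains at most $2+(t-s)/m^4$ markers. By (R2), each diagonal product between markers has norm at most $e^{Cm^2}$. Therefore
$$\|\tilde G_{s,t}\|\le\exp\big(Cm^2+C(t-s)/m^2\big). \tag{8.4}$$
If $[s,t)$ contains no resonance, we also have
$$|(G_{s,t})_{11}|\ge(c_1/2)^{2+(t-s)/m^4},\qquad c_1=1-e^{-\gamma}. \tag{8.5}$$

To prove (8.5), group the markers in $[s,t)$ into clusters, each a single marker or a pair at distance at most $m^2$. The matrix $Q$ of a cluster is $J$ or $J\operatorname{diag}(1,e^{\gamma X_{i,j}})J$. By (8.2) and the integrality of $X_{i,j}$, we have $|Q_{11}|\ge c_1$. Also $\|Q\|\le2$ for a single marker, and $\|Q\|\le4e^{\gamma m^2}$ for a pair.

Call $v_2/v_1$ the slope of a vector. Suppose a vector enters a cluster with slope at most $c_1/(2\|Q\|)$ in absolute value. Its first coordinate is then multiplied by at least $c_1/2$ in absolute value, and it leaves with slope at most $4\|Q\|/c_1$.

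The gap to the next cluster exceeds $m^2$. By (R1), it is at least $m^4$ if either cluster is a pair. By (R2), a gap of length $u\ge m^2$ multiplies the slope by at most $e^{-au/2}$. So for large $m$ the entry condition holds at the next cluster. Induction, starting from $e_1$, proves (8.5).

Now translate time so that the resonance is at $0$, and let $L-1$ be the next marker. Put $g=G_{0,L}$ and $h=h_{0,L}$. Then $g_{11}=0$. Define slopes by
$$G_{-M,0}\,e_1\parallel(1,\zeta_M)^T,\qquad e_1^TG_{L,M}\parallel(1,\zeta'_M).$$
By (R1) there are no other markers in $[-m^4,m^4]$, so $\zeta_{m^4}=\zeta'_{m^4}=0$. Since $De_1=(1,u)^T$ with $|u|\le1$,
$$|\zeta_M-\zeta_{M-1}|\le\frac{|\det G_{-M+1,0}|}{|(G_{-M,0})_{11}\,(G_{-M+1,0})_{11}|}.$$
The same calculation applies to rows. Using (R2), (8.5) and $L\le m^2+1$, we get
$$|\zeta_M-\zeta_{M-1}|,\ |\zeta'_M-\zeta'_{M-1}|\le e^{-(a-\epsilon)M}\qquad(m^4<M\le n). \tag{8.6}$$

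### 8.3. Solving the cancellation equation

In this subsection, functions are defined on the whole set of points with a resonance at $0$. There $L$, $g$ and $h$ depend only on the coordinates in $[0,2m^2]$, and $\|(g\oplus h)^{\pm1}\|\le e^{Cm^2}$.

Let $\mathcal B$ be the space of arrays $f=(f_{M,M'})_{0\le M,M'\le n}$, where $f_{M,M'}$ is a real function of the coordinates in $[-M,M'+2m^2]$. Give it the norm
$$\|f\|=\sum_{M,M'}e^{(a-2\epsilon)(M+M')}\|f_{M,M'}\|_\infty .$$
Multiply arrays bilinearly, assigning the product of two entries to the componentwise maximum of their indices. Then $\mathcal B$ is a Banach algebra, and the sum $[f]=\sum f_{M,M'}$ is multiplicative. Let $f^-$ be the part of $f$ with $M\ge M'$, and let $f^+=f-f^-$.

Define $U,V\in\mathcal B$ as follows. For $m^4<M\le n$, put $U_{M,0}=\zeta_M-\zeta_{M-1}$ wherever this difference is defined and satisfies the bound in (8.6), and put $U_{M,0}=0$ elsewhere. Define $V_{0,M}$ in the same way from $\zeta'$. All other entries are zero. Then $\|U\|,\|V\|\le Ce^{-\epsilon m^4}$.

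Put $\xi=e^{-m^3}$. For large $m$, the map
$$f\mapsto-\xi^{-1}\big(g_{12}U+g_{21}V+g_{22}UV+hf^-f^+\big)$$
is a contraction of the closed ball of radius $e^{-\epsilon m^4/2}$. Indeed, on this ball its norm is at most $e^{m^3+Cm^2-\epsilon m^4}$, and its Lipschitz constant is at most $e^{m^3+Cm^2-\epsilon m^4/2}$.

Let $f$ be the fixed point, and put $\phi=[f^-]$ and $\psi=[f^+]$. On the translated event $\mathcal E$, (8.6) gives $[U]=\zeta_n$ and $[V]=\zeta'_n$. So on that event
$$g_{12}\zeta_n+g_{21}\zeta'_n+g_{22}\zeta_n\zeta'_n+\xi(\phi+\psi)+h\phi\psi=0. \tag{8.7}$$

### 8.4. The perturbation

Let $E_{ij}$ denote the matrix units. A resonance at $0$ attaches the following matrices to the following times.

1. At time $0$, it attaches $\xi\,(g\oplus h)^{-1}(E_{13}+E_{31})$.
2. For each $M\ge M'$, at time $t=-1-\lfloor(M-M')/2\rfloor$, it attaches $f_{M,M'}\,\tilde G_{t,0}^{-1}E_{31}\tilde G_{t,0}$.
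3. For each $M<M'$, at time $t=L+\lfloor(M'-M)/2\rfloor$, it attaches $f_{M,M'}\,\tilde G_{L,t}E_{13}\tilde G_{L,t}^{-1}$.

In cases 2 and 3, omit the term if the conjugated matrix unit has norm greater than
$$\exp\big((b+\epsilon)|M-M'|/2+m^3\big). \tag{8.8}$$
Resonances at other times attach matrices by translation. Let $Y(z)$ be the sum of all matrices attached to time $0$, and define
$$B_m=\tilde D\,(I+Y).$$
This is a locally constant function.

**Convergence in $C^\alpha$.** A term with index $(M,M')$ depends only on the coordinates in $[-M-1,M'+2m^2]$. These lie within $(M+M')/2+3m^2$ of the time to which it is attached. Separate the at most $m^2$ values of $L$, and apply (8.1) and (8.8):
$$\|Y\|_{C^\alpha}\le\xi e^{Cm^2}+e^{2m^3}\sum_{M,M'}e^{(\alpha+b+\epsilon)(M+M')/2}\|f_{M,M'}\|_\infty .$$
Our choice of $\epsilon$ gives $(\alpha+b+\epsilon)/2<a-2\epsilon$. Hence
$$\|Y\|_{C^\alpha}\le e^{Cm^2-m^3}+e^{2m^3-\epsilon m^4/2}\to0 .$$
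So $B_m$ is invertible for large $m$, and $B_m\to A$ in $C^\alpha$.

**Drop of the exponent.** Work on $\mathcal E$, with the resonance translated to $0$. By (R3), no other resonance affects the original time interval $[0,3n)$.

The conjugated matrix units have norms at most $h_{t,0}^{-1}\|G_{t,0}\|$ and $h_{L,t}^{-1}\|G_{L,t}\|$. By (R2) and (8.4), these are below (8.8), so no term is omitted. Since $E_{13}^2=E_{31}^2=0$, the product of $B_m$ over $[-n,n)$ is exactly
$$\tilde G_{L,n}\,Q\,\tilde G_{-n,0},\qquad Q=(I+\psi E_{13})\big(g\oplus h+\xi(E_{13}+E_{31})\big)(I+\phi E_{31}).$$
Here $\|Q\|\le e^{Cm^2}$. Because $g_{11}=0$, equation (8.7) says precisely that
$$(1,\zeta'_n,0)\,Q\,(1,\zeta_n,0)^T=0. \tag{8.9}$$

A $2\times2$ matrix $G$ with $G_{11}\ne0$ satisfies
$$G=\frac{(Ge_1)(e_1^TG)}{G_{11}}+\frac{\det G}{G_{11}}E_{22}.$$
By (R2), (8.4) and (8.5), there are therefore vectors $u,u'$ of norm at most $e^{o(n)}$ with
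$$\tilde G_{-n,0}=(1,\zeta_n,0)^Tu^T+O(e^{-bn/2}),\qquad \tilde G_{L,n}=u'\,(1,\zeta'_n,0)+O(e^{-bn/2}).$$
By (8.9), the product over $[-n,n)$ has norm at most $e^{-bn/2+o(n)}$. The rest of the original interval $[0,3n)$ contributes at most $e^{o(n)}$, by (8.4). Thus
$$\log\|B_m^{3n}\|\le-bn/2+o(n)\qquad\text{on }\mathcal E .$$

Finally, for every fixed $s$, subadditivity and uniform convergence give
$$\limsup_m\frac1{3n}\int\log^+\|B_m^{3n}\|\,d\mu\le\frac1s\int\log^+\|A^s\|\,d\mu .$$
The right side tends to $0$ as $s\to\infty$, because $\lambda_1(A,\mu)=0$. Together with (8.3), this yields
$$\limsup_m\lambda_1(B_m,\mu)\le\limsup_m\frac1{3n}\int\log\|B_m^{3n}\|\,d\mu\le-\frac b{120}<0=\lambda_1(A,\mu).$$
Theorem C is proved. ∎
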